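\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,fullpage}
\usepackage[T1]{fontenc}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}\newcommand{\Kb}{{\bar K}}
\newcommand{\scrX}{\mathscr{X}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\bL}{\mathbb{L}}\newcommand{\bM}{\mathbb{M}}\newcommand{\bN}{\mathbb{N}}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\tors}{\mathrm{tors}}\newcommand{\ox}{\otimes}
\renewcommand{\O}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\reg}{reg}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{thr}{Theorem}[section]
\newtheorem{lmm}[thr]{Lemma}
\newtheorem{prp}[thr]{Proposition}
\newtheorem{crl}[thr]{Corollary}
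\theoremstyle{definition}\newtheorem{dfn}[thr]{Definition}
\theoremstyle{remark}\newtheorem{prg}[thr]{-}

\title{The $p$-adic closure of rational equivalence on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a K3 surface over a finite extension $K$ of $\Q_p$, with arbitrary reduction. We prove that the geometric rational equivalence class of every $K$-point is dense in $X(K)$. The closure of its class in $CH_0(X)$ consists exactly of the points which differ from it by a divisible class. The same holds for effective zero-cycles of any degree. The first statement comes from a dense supply of constant cycle arcs. The second also requires the image of the syntomic regulator on $CH^2(X,1)$, which we control with the same arcs.
\end{abstract}

\section*{Introduction}
Let $K$ be a finite extension of $\Q_p$ and $X$ a smooth projective surface over $K$. For every $N$ the class of a point $y\in X(K)$ in $CH_0(X)/N$ is a locally constant function of $y$. Hence, if $y$ is a limit of points rationally equivalent to $x$, the class $[y]-[x]$ is \emph{divisible}, \textit{i.e.}, it lies in $N\,CH_0(X)$ for all $N$. When $X$ carries a non-zero $2$-form there is no evident reason for a converse, since by Mumford \cite{Mum} a rational equivalence class lies in a countable union of curves. The main result of this paper is that the converse holds for every K3 surface.

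More precisely, let $X$ be a K3 surface, $E$ an \'etale $K$-algebra of degree $n$ and $z$ an effective zero-cycle of degree $n$. A point $y\in X(E)$ defines a zero-cycle $[y]$ of degree $n$. With no assumption on $p$, on the Picard number or on the reduction of $X$, we prove the following.
\begin{enumerate}[(i)]
\item The points $y$ with $[y]=[z]$ in $CH_0(X_\Kb)$ are dense in $X(E)$ (see Theorem~\ref{thr:density}).
\item The closure of $\{y\in X(E):[y]=[z]\text{ in }CH_0(X)\}$ is the set of all $y$ such that $[y]-[z]$ is divisible. This set is open, and the number of such sets is bounded independently of $E$ (see Theorem~\ref{thr:closure}).
\item If $X$ is defined over a number field, the algebraic points whose class is the one predicted by Bloch and Beilinson are dense in $X(K)$ (see Cor.~\ref{crl:density}).
\end{enumerate}

Statement (i) is a $p$-adic counterpart of a theorem of Maclean \cite{Mac} on general complex K3 surfaces. The use of two families of elliptic curves comes from her paper, and the use of torsion multisections as constant cycle curves from Huybrechts and Voisin \cite{Huy}. Two difficulties are new over $K$. Torsion points of an elliptic curve are discrete, and a given $K$-point need not lie on an elliptic curve defined over $K$. We overcome the first near a Tate curve, where torsion multisections do accumulate (see Prop.~\ref{prp:sections}). For the second we deform a curve of large genus (see Prop.~\ref{prp:approx}). This argument is modelled on Green's density criterion for Noether--Lefschetz loci \cite[\S5.3]{Voi}, with $\Q_p$ in place of $\mathbb R$.

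To pass from (i) to (ii) one has to exclude divisible torsion in $CH_0(X)$. This is a question on the image of the regulator on $CH^2(X,1)$. Its syntomic form was constructed by Besser \cite{Bes}, on relative higher Chow groups by Chiarellotto, Ciccioni and Mazzari \cite{CCM}, and for arbitrary reduction by Nekov\'a\v r and Nizio\l\ \cite{NN}. Divisible torsion does occur on surfaces of degree at least $5$, by Asakura and Saito \cite{AS1}. Finiteness results for certain products of elliptic curves are due to Langer--Saito \cite{LS} and Spie\ss\ \cite{Spi}, and for a particular elliptic K3 surface to Asakura--Sato \cite{AS2}. The real regulator of a general K3 surface was treated by Chen and Lewis \cite{CL}. We know no published result covering all K3 surfaces, so \S\S\ref{sec:vert}--\ref{sec:div} prove what is needed. Along the way one finds the decomposition of $CH_0(X)$ conjectured by Colliot-Th\'el\`ene \cite{CT}, whose prime-to-$p$ part is a theorem of Saito and Sato \cite{SS}.

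The method depends on the triviality of the canonical bundle. It does not settle Colliot-Th\'el\`ene's conjecture in general, and it says nothing about the regulator over a number field.

\paragraph*{Notation}
Throughout, $X$ is a projective K3 surface over $K$. We write $R$ for the ring of integers of $K$, $k$ for its residue field, and $L$ for a finite extension of $K$ in $\Kb$. Sets of $L$-points carry the $p$-adic topology. Results over $\C$ are applied to $\Kb$ through an abstract isomorphism. The degree zero part of $CH_0(X)$ is $A_0(X)$.

Let $o\in CH_0(X_\Kb)$ be the Beauville--Voisin class. Points of rational curves have class $o$, and the product of two divisors is a multiple of $o$ \cite{BV}. We call a point of $X(\Kb)$ \emph{special} if its class is $o$. We use the same word for a point, or a section, of a variety mapping to $X$ if its image is special. The group $CH_0(X_\Kb)$ is torsion free \cite{Roi}.

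\section{Special arcs}
A \emph{polygon} is a morphism $P\to X_\Kb$ from a cycle of one or more projective lines which maps the components birationally onto distinct curves. The next lemma is close to the results of \cite{CG}. We give a direct proof.

\begin{lmm}[Polygons]\label{lmm:polygon}
There are a smooth pointed curve $(B,b_0)$ over $\Kb$, a family $\cF\to B$ of nodal curves of genus one with smooth generic fiber, and a dominant morphism $\cF\to X_\Kb$ whose restriction to the fiber $P$ over $b_0$ is a polygon.
\end{lmm}
\begin{proof}
We work over $\C$. There are infinitely many rational curves on $X$ \cite[Theorem A]{CGL}, and finitely many of bounded degree. Let $\mathcal U$ be the group of rational functions whose divisor is supported on rational curves. As $\Pic X$ is finitely generated, almost every rational curve occurs in the divisor of an element of $\mathcal U$. Fix a non-constant $f\in\mathcal U$. If $\mathcal U$ were algebraic over $\C(f)$, these curves would lie in members of the pencil defined by $f$, and so have bounded degree. Hence $\mathcal U$ contains algebraically independent functions $f,g$.

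Take a log resolution of their divisors. The form $\eta=d\log f\wedge d\log g$ has logarithmic poles along smooth rational curves. It is not holomorphic, since $\int\eta\wedge\bar\eta$ diverges on $\Gm^2$. Along each polar curve its residue has at least two poles, and these are crossings with other polar curves. So the polar curves contain a cycle. The exceptional curves form a forest, and contracting those in the cycle gives a polygon $P$.

On a K3 surface every component of the space of stable maps of genus $g$ has dimension at least $g$ \cite[\S2]{CGL}. So $P$ moves in a non-constant family. A singular nearby member is a polygon, and it has the same image as $P$ because rational curves do not move. There are only finitely many polygons with a given image. Thus the general member is smooth and its image moves.
\end{proof}

\begin{prg}[The elliptic family]\label{prg:family}
By \cite[Theorem A]{CG}, $X_\Kb$ contains non-isotrivial families of integral curves of geometric genus one and arbitrarily large degree. Choose one of degree larger than that of $P$. Its members meet the image of $P$. Otherwise, by the Hodge index theorem, they would be fibers of an elliptic fibration and the class of $P$ would be a multiple of theirs. So they meet the image of some component $Q$ of $P$. Let $Q^\circ\simeq\Gm$ be the complement of the nodes of $P$ in $Q$.

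Normalize the family. The pull-back of the $2$-form of $X$ vanishes only along fibers, so the map to $X$ is \'etale once we shrink the base. We take a moving point above $Q^\circ$ as origin. This gives a smooth geometrically connected affine curve $S$, a non-isotrivial elliptic scheme $\cE\to S$, and \'etale maps
\[
\phi:\cE\to X,\qquad \theta:S\to Q^\circ
\]
such that $\phi(0_t)$ is the image of $\theta(t)$. All these data are defined over a finite extension $K_1$ of $K$. On a fiber $E_t$ the map $u\mapsto[\phi(u)]-o$ is a homomorphism to a torsion free group. Hence
\begin{equation}\label{eq:span}
\text{a point of $E_t$ which lies in the $\Q$-span of special points is special.}
\end{equation}
Shrinking $S$, we fix an \'etale coordinate $t$ and a nowhere zero invariant differential $\omega$. For $L\supset K_1$ the logarithm $\log:\cE(L)\to L$ is locally analytic and its zeros are the torsion points. The pair $(t,\log)$ is a system of coordinates at every point of $\cE(L)$.
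\end{prg}

\begin{prg}[Tate coordinates]\label{prg:tate}
Let $\cF^\circ\subset\cF$ be the union of $Q^\circ$ and the smooth fibers. By an \emph{origin} we mean a special section $e$ of $\cF^\circ$ near $b_0$, defined after a finite base change of $B$. Any section makes $\cF^\circ$ the identity component of the N\'eron model.

Origins exist. Indeed, let $e_0$ be a section and $H$ an ample divisor on $X$, of degree $d$ on the fibers. For some $M>0$ the class $M(H-de_0)$ is a section of the identity component. Dividing it by $Md$ gives a section $e$ with $Md\,e\sim MH$ on the smooth fibers, and this section is special.

Given an origin, let $w$ be a multiplicative coordinate on $Q^\circ$ with $w(e(b_0))=1$. After a finite extension of $K_1$, the Tate parameter is $s^m$ for an analytic coordinate $s$ at $b_0$. Tate's series define an analytic map $(s,w)\mapsto\cF^\circ$ near each point of $\{0\}\times\Gm$. It is the identity of $Q^\circ$ for $s=0$, and it is induced by $\Gm\to\Gm/s^{m\Z}$ for $s\ne0$. The points with $w^N=s$ are $Nm$-torsion. So their images lie on an algebraic curve of special points of $X$.
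\end{prg}

\begin{lmm}[Jets]\label{lmm:jets}
Let $\ell_1,\dots,\ell_r$ be $L$-linearly independent power series converging on a disc in $L$, with $r\ge2[L:\Q_p]$. Put $\ell_a=\sum a_k\ell_k$. For $t$ in a dense open subset of the disc, the map $\Q_p^r\to L^2$, $a\mapsto(\ell_a(t),\ell'_a(t))$, is surjective.
\end{lmm}
\begin{proof}
We may assume $r=2[L:\Q_p]$. For each embedding $\iota:L\to\Kb$ take a variable $t_\iota$ and the two rows $(\ell_k^\iota(t_\iota))_k$ and $(\ell_k^{\iota\,\prime}(t_\iota))_k$. Let $\delta$ be the determinant of all these rows. Any subspace of $\Kb^r$ of dimension at least $2$ gives two independent combinations of the $\ell^\iota_k$, and their Wronskian is not zero. So we can choose the $t_\iota$ one after the other in such a way that the kernel drops by two each time. Thus $\delta\ne0$.

The functions $\iota(t)$ are obtained from $\Q_p$-coordinates on $L$ by an invertible linear substitution. Therefore
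\begin{equation}\label{eq:separate}
\text{a convergent series which vanishes at $(\iota t)_\iota$ for all $t$ in a non-empty open set is zero.}
\end{equation}
Apply this to $\delta$.
\end{proof}

A \emph{chain} is a $\Q$-linear combination of pairs $(C\to X,f)$, where $C$ is a smooth projective curve and $f$ an invertible rational function. Its divisor is a zero-cycle on $X$. In a \emph{family of chains} each $C$ is smooth and projective over the base, and $f$ is the ratio of two sections of a line bundle, neither of which vanishes on a component of a fiber.

\begin{prp}[Special sections]\label{prp:sections}
After enlarging $K_1$ the following holds. Let $L\supset K_1$ and $r\ge2[L:\Q_p]$. There is a dense open set of points $t_0\in S(L)$ which have an \'etale neighborhood $S'$, with residue field $L$ at $t_0$, carrying special sections $\sigma_1,\dots,\sigma_r$ of $\cE$ such that
\begin{enumerate}[(i)]
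\item the germs $\ell_k=\log\sigma_k$ are linearly independent over $L$;
\item the map $\Q_p^r\to L^2$, $a\mapsto(\ell_a(t_0),\ell_a'(t_0))$, is surjective;
\item there are families of chains $\eta_k$ over $S'$ with $\dv\eta_k(t)=[\phi\sigma_k(t)]-[\phi(0_t)]$.
\end{enumerate}
\end{prp}
\begin{proof}
The conditions are open in $t_0$. For any special section, (iii) holds after removing finitely many points of $S'$. Indeed the cycle in question vanishes at a very general $\Kb$-point, so it is torsion at the generic point.

Fix an origin $e$ and a point $t_1\in S(L)$. Suppose first that $|w(\theta(t_1))|\ne1$. Inverting $w$ if necessary, we assume this number is less than $1$. As $\phi$ is \'etale, near $(0,w(\theta(t_1)))$ the map $(s,w)\mapsto X$ lifts to $\cE$ near $0_{t_1}$. The lift takes $\{s=0\}$ isomorphically to the zero section. So we can use $(s,t)$ as coordinates and write
\[
\log=s^{\nu}b(s,t),\qquad w=w(s,t),\qquad \nu\ge1,\quad b(0,t)\not\equiv0 .
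\]
Work on a small closed bidisc on which $|w|$ is constant, and put $v(t)=w(0,t)$. This function is not constant. For large $N$ the map $s\mapsto w(s,t)^N$ is a contraction. So $s=w(s,t)^N$ has a solution $s_N(t)$ on the whole $t$-disc, and $s_N\to0$ for the Gauss norm. Hence $s_N/v^N\to1$. Put $\ell_N=s_N^\nu\, b(s_N,t)$. Then
\[
\ell_{N+j}/v^{\nu N}\longrightarrow v^{\nu j}\,b(0,t)\qquad(N\to\infty),
\]
so $\ell_{N+1},\dots,\ell_{N+r}$ are linearly independent for large $N$. By \ref{prg:tate} their graphs lie on algebraic curves of special points of $\cE$. Away from finitely many $t$, they are therefore the logarithms of special sections over an \'etale neighborhood. By Lemma~\ref{lmm:jets}, suitable points $t_0$ exist arbitrarily near $t_1$.

It remains to find a second origin $e'$ with $|w(e'(b_0))|\ne1$, for then one of $e,e'$ applies to every $t_1$. Over some $L$, take a point $t_0$ as just constructed such that $\phi(0_{t_0})$ is a smooth point of the image of $Q$. By (ii) some $\ell_a$ has a simple zero at $t_0$. Approximating $a$ and scaling, we get $a\in\Z^r$ such that $\sum a_k\sigma_k$ crosses the zero section transversally at a point $t_2$ near $t_0$. The image of this section is an irreducible curve of special points through $\phi(0_{t_2})$, different from the image of $Q$. Its inverse image in $\cF^\circ$ has a horizontal branch through $\theta(t_2)$. This branch gives $e'$.
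\end{proof}

\begin{dfn}\label{dfn:good}
A point $u\in\cE(L)$ is \emph{good} if it lies over a point $t_0$ as in Prop.~\ref{prp:sections}. We then fix the sections $\sigma_k$. For $a\in\Q_p^r$ the \emph{arc} $\Gamma_a$ is defined near $u$ by $\log=\ell_a(t)$. It is \emph{rational} if $a\in\Q^r$.
\end{dfn}
By \eqref{eq:span} rational arcs consist of special points. By (ii) every line at $u$ transversal to the fiber is tangent to an arc through $u$. Through $\phi$ we also regard arcs as subsets of $X(L)$.

\section{Density}
Let $C\subset X$ be a smooth ample curve. Its genus is at least $2$, so $\phi^{-1}(C)\to S$ is quasi-finite and good points are dense in $\phi^{-1}(C)(L)$. For $w\in C(L)$ let $\Tr w$ be the sum of its $[L:K]$ conjugates.

\begin{prp}[Approximation]\label{prp:approx}
Let $Y,Z\subset C$ be disjoint reduced finite subschemes, possibly empty, with $h^0(\omega_C(-Z))\ge h^0(\omega_C(-Y))$. Let $z$ be a $\Q$-divisor supported on $Z$. Any non-empty finite list of good points of $\phi^{-1}(C)(L)$ can be completed to a list $u_1,\dots,u_N$ of such points with the following property.

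Fix a neighborhood of $(C,Y,u_1,\dots,u_N)$. Then for all $n$ in a non-empty $p$-adically open subset of
\[
\Big\{n\in\Q^N:\ \deg z-\deg Y+[L:K]\sum n_i=0\Big\}
\]
this neighborhood contains a point $(C',Y',u_1',\dots,u_N')$ such that
\begin{enumerate}[(i)]
\item $C'\in|C|(K)$ contains $Z$, and $Y'$ is given by a $K$-morphism $Y\to C'$;
\item $u_i'$ lies on a rational arc and $w_i'=\phi(u_i')$ lies on $C'$;
\item $z-Y'+\sum n_i\Tr w_i'=0$ in $\Pic(C')\ox\Q$.
\end{enumerate}
\end{prp}
\begin{proof}
The normal bundle of $C$ is $\omega_C$ and $H^1(X,\O)=0$. So the members of $|C|$ containing $Z$ form a projective space with tangent space $H^0(\omega_C(-Z))$. Let $W=H^0(\omega_C(-Y))$, of dimension $m$, and choose $V\subset H^0(\omega_C(-Z))$ of dimension $m$. Write $w_i=\phi(u_i)$. Adding points and renumbering, we may assume that $w_1,\dots,w_m$ impose independent conditions on $V$ and on $W$.

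We first solve (iii) with coefficients in $\Q_p$. Extend the logarithm of the Jacobian, with values in $H^0(\omega_C)^\vee$, linearly to $\Q_p$-divisors of degree zero. As $w,w'$ range over a non-empty open subset of $C(L)$, the vectors $\log(\Tr w-\Tr w')$ span this space over $\Q_p$. Indeed, if $\Tr_{L/\Q_p}\int^w\alpha$ is locally constant, differentiation gives $\alpha=0$. So after adding more good points we can find $n\in\Q_p^N$, with $n_1=\dots=n_m=1$, such that $z-Y+\sum n_i\Tr w_i$ has degree zero and logarithm zero.

Choose arcs $\Gamma_{a_i}$ through $w_i$ transversal to $C$. For $(C',a_i')$ near $(C,a_i)$ let $w_i'$ be the point of $C'\cap\Gamma_{a_i'}$ near $w_i$. Consider the $\Q_p$-analytic equation
\begin{equation}\label{eq:log}
\log\Big(z-Y'+\sum n_i'\Tr w_i'\Big)=0\quad\text{in }H^0(\omega_{C'})^\vee,
\end{equation}
with unknowns $(C',Y')$ and parameters $(n',a')$. Its derivative in the unknowns at the given solution is $K$-linear. Moving $Y'$ along $C$ yields the annihilator of $W$. So the derivative is surjective if the induced bilinear form on $V\times W$ is non-degenerate.

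We are free to choose the tangent line of $\Gamma_{a_i}$, with two exceptions. Changing its slope by $s_i\in L$ changes the velocity of $w_i'$ by a vector tangent to $C$, proportional to the normal velocity of $C'$ at $w_i$. In local coordinates, this adds to the bilinear form the term
\[
(\alpha,\beta)\longmapsto\sum_{i\le m}\Tr_{L/K}\big(s_i\,\alpha(w_i)\beta(w_i)\big).
\]
The determinant is a polynomial in the conjugates of the $s_i$. The coefficient of $s_1\cdots s_m$ is the product of the determinants of evaluation of $V$ and of $W$ at $w_1,\dots,w_m$, which is not zero. So the form is non-degenerate for general slopes.

By the implicit function theorem, \eqref{eq:log} has a solution in the given neighborhood for all $(n',a')$ near $(n,a)$. Take $n'$ and $a'$ rational. A $\Q$-divisor with logarithm zero is trivial in $\Pic(C')\ox\Q$.
\end{proof}

\begin{thr}[Density]\label{thr:density}
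Let $E$ be an \'etale $K$-algebra of degree $n$. Let $z$ be a zero-cycle on $X$ with rational coefficients whose support has degree at most $n$. Then the points $y\in X(E)$ such that
\[
[y]=[z]+(n-\deg z)\,o\quad\text{in }CH_0(X_\Kb)\ox\Q
\]
are dense in $X(E)$.
\end{thr}
\begin{proof}
Let $Z$ be the support of $z$. A non-empty open subset of $X(E)$ contains a closed immersion of $Y=\Spec E$ with image disjoint from $Z$. Let $C$ be a general hypersurface section of large degree through $Y\cup Z$. It is smooth and meets $\phi(\cE)$. The points of $Y\cup Z$ impose independent conditions on $\omega_C=\O_C(C)$, so $h^0(\omega_C(-Z))\ge h^0(\omega_C(-Y))$. Choose $L$ such that $\phi^{-1}(C)(L)$ is not empty and apply Prop.~\ref{prp:approx}. The points $w_i'$ and their conjugates are special, so $Y'$ has the required class.
\end{proof}

We will use that the map $X(E)\to CH_0(X)/N$ is locally constant \cite[Lemme 1.8]{Wit}.

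\begin{crl}\label{crl:density}
\begin{enumerate}[(i)]
\item The group $A_0(X)/A_0(X)_\tors$ is uniquely divisible.
\item If $X$ is defined over a number field contained in $K$, the special points with algebraic coordinates are dense in $X(K)$.
\end{enumerate}
\end{crl}
\begin{proof}
Taking $z=0$ and $n=1$ over $L$, we see that special points are dense in $X(L)$ for every $L$.

i) Every zero-cycle is congruent modulo $N\,CH_0(X)$ to a cycle of the same degree supported on special points. In degree zero such a cycle is torsion.

ii) Let $K^h$ be the field of algebraic numbers in $K$ and let $y\in X(K)$ be special. Its Zariski closure $T$ over $K^h$ consists of special points, by specialization, and is smooth at $y$. As $K^h$ is henselian and dense in $K$, the point $y$ is a limit of points of $T(K^h)$.
\end{proof}

\section{Vertical cycles}\label{sec:vert}
Let $\scrX$ be a regular projective flat model of $X$ over $R$ whose reduced special fiber $\bigcup E_i$ has strict normal crossings. It exists by \cite[Cor.~1.3]{CP}, followed by vertical blow-ups \cite{CJS,KW}. Let $H$ be a very ample divisor on $\scrX$.

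Given a pair $(C\to X,f)$ over $L$, choose a proper flat model of $C$ mapping to $\scrX$. Push forward the vertical part of the divisor of $f$ and divide by $[L:K]$. This defines the \emph{boundary} $\partial\eta\in CH_1(\scrX_k)\ox\Q$ of a chain $\eta$.

\begin{lmm}[Local constancy]\label{lmm:const}
For a family of chains over a smooth $L$-variety $T$, the map $t\mapsto\partial\eta(t)$ is locally constant on $T(L)$.
\end{lmm}
\begin{proof}
Let $t_0\in T(L)$ and $f=s/s'$. We may assume that $T$ is affine, with a flat model on which $t_0$ is integral. By Raynaud--Gruson flattening, after a blow-up in the special fiber the curves extend to a flat projective family which maps to $\scrX$ and to which the line bundle extends. Multiplying by a power of $p$, we may assume that $s$ and $s'$ extend.

The vertical multiplicities of $s(t)$ are the lengths of $\O_\xi/(s(t))$ at the generic points $\xi$ of the special fiber. Suppose that $p^N$ kills these rings for $t=t_0$. If $t\equiv t_0$ modulo $p^{N+1}$, all the data agree modulo $p^{N+1}$, and the lengths agree by Nakayama's lemma. The same holds for $s'$.
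\end{proof}

Fix a homomorphism $h:CH_1(\scrX)\to\Q$. For $x\in X(\Kb)$ let $h(x)$ be its value on the closure of $x$, divided by $[K(x):K]$. We extend this linearly to geometric zero-cycles, and to divisors on curves mapping to $X$. Then $h(\dv\eta)=-h(\partial\eta)$, so $h(\dv\eta)$ is locally constant in families of chains.

\begin{lmm}[Potentials]\label{lmm:potential}
To each smooth projective connected curve $C\to X_\Kb$, with Jacobian $J$, one can attach a homomorphism $\chi_C:J(\Kb)\to\Q$ such that
\[
\tilde h_C(D):=h(D)-\chi_C(D)
\]
is locally constant on the $L$-points of any smooth family of pairs $(C,D)$ with $\deg D=0$. If $h$ vanishes on the principal divisors of $C$, then $\tilde h_C=0$.
\end{lmm}
\begin{proof}
After enlarging $L$, choose \'etale locally on the base a non-special effective divisor $D_0$ of degree equal to the genus. For $u\in J$ near $0$ let $D(u)+D_0$ be the effective divisor in the class $u+D_0$. The divisors $D(u)+D(u')-D(u+u')$ are principal. By Lemma~\ref{lmm:const}, the map $u\mapsto h(D(u))$ is additive on an open subgroup of $J(L)$, whose radius is locally uniform on the base. It extends uniquely to a homomorphism $\chi_C$ on $J(L)$. For $m$ sufficiently divisible we have
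\[
m\,\tilde h_C(D)=h\big(mD-D(m[D])\big),
\]
and this is locally constant by the same lemma.

A locally constant homomorphism from the compact group $J(L)$ to $\Q$ is zero. Hence $\chi_C$ does not depend on $L$ or on the choices. The last assertion follows for the same reason.
\end{proof}

\begin{prp}\label{prp:vertical}
A one-cycle on $\scrX_k$ whose intersection number with every $E_i$ is zero is torsion in $CH_1(\scrX)$.
\end{prp}
\begin{proof}
We show that on vertical cycles any $h$ is a combination of the intersection numbers with the $E_i$. By Zariski's lemma the kernel of the matrix $(E_i\cdot E_j\cdot H)$ is spanned by $\scrX_k$, and $h(\scrX_k\cdot H)=0$. Subtracting such a combination, we may assume $h(E_j\cdot H)=0$ for all $j$. We must then prove that $h$ vanishes on vertical curves.

For $u\in E_t(\Kb)$ put
\[
g(u)=h(\phi(u))-\chi_{E_t}(u)=\tilde h_{E_t}([u]-[0_t])+h(\phi(0_t)).
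\]
The point $\phi(0_t)$ moves on a rational curve, so $g$ is locally constant on $\cE(L)$.

\emph{Near a good point, $g=h\circ\phi$ on rational arcs.} By Prop.~\ref{prp:sections}~(iii) the numbers $c_k=\chi_{E_t}(\sigma_k(t))$ are constant near $t_0$. Choose $a_0$ such that $\ell_{a_0}$ has a simple zero at $t_0$. For $a\in\Q^r$ near $a_0$ the function $\ell_a$ has a zero $t$ near $t_0$. There $\sum a_k\sigma_k(t)=0$ in $E_t\ox\Q$, so $\sum a_kc_k=0$. Thus all the $c_k$ vanish, and so does $\chi$ on rational arcs.

\emph{For a smooth ample curve $C\subset X_\Kb$ and points $u_1,u_2\in\phi^{-1}(C)$ we have}
\begin{equation}\label{eq:glue}
\tilde h_C\big([\phi(u_1)]-[\phi(u_2)]\big)=g(u_1)-g(u_2).
\end{equation}
Let everything be defined over $L$. Both sides are locally constant, so we may assume the two points good. Apply Prop.~\ref{prp:approx} over $L$, with $Y$ and $Z$ empty and a small neighborhood. For $n$ in an open subset of $\{\sum n_i=0\}$ we get
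\[
\tilde h_C\Big(\sum n_iw_i\Big)=\tilde h_{C'}\Big(\sum n_iw_i'\Big)=\sum n_ih(w_i')=\sum n_ig(u_i')=\sum n_ig(u_i).
\]
Both ends are linear in $n$, which gives \eqref{eq:glue}.

\emph{The function $g$ is constant.} Let $u_1,u_2\in\cE(L)$. Consider the hypersurfaces of large degree over $\O_L$ containing the closures of $\phi(u_1)$ and $\phi(u_2)$. Their reductions are very ample away from at most two points. By Bertini, after enlarging $L$, one of them cuts an irreducible curve on each geometric component of $\scrX_k$. Changing it without changing its reduction, we make its generic fiber $C$ smooth. Every boundary $\partial(C,f)$ is then a combination of the classes $E_j\cdot H$. So $\tilde h_C=0$, and $g(u_1)=g(u_2)$ by \eqref{eq:glue}.

Finally let $\Gamma$ be an integral vertical curve. Choose a hypersurface section of $\scrX$ containing $\Gamma$ but no $E_i$, whose generic fiber $C$ is smooth and meets $\phi(\cE)$. By \eqref{eq:glue} and local constancy, $\tilde h_C=0$. Hence $h(\partial(C,f))=0$ for all $f$. On the normalization of the hypersurface section, take $f$ of order one along a curve above $\Gamma$ and of order zero along the other vertical curves. This gives $h(\Gamma)=0$.
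\end{proof}

\section{The syntomic regulator}\label{sec:reg}
\begin{prg}[Setting]\label{prg:setting}
In this section we assume that $K=K_1$, that $S(K)$ is not empty and that $\Pic X=\Pic X_\Kb$. Put $d=[K:\Q_p]$ and
\[
V=H^2(X_\Kb,\Q_p(2)),\qquad T=V/(\Pic X\ox\Q_p(1)).
\]
The classes in $CH^2(X,1)\ox\Q$ are represented by the chains with divisor zero, which we call \emph{cycles}. We have the regulator and the Bloch--Kato exponential
\[
CH^2(X,1)\xrightarrow{\ \reg\ }H^1(K,V)\xleftarrow{\ \exp\ }H^2_\dR(X)/F^2 .
\]
The monodromy-weight theorem for surfaces \cite{Mok}, applied to a semistable alteration, gives $D_{\rm cris}(V)^{\varphi=1}=0$. So $\exp$ is injective. When $\scrX$ is smooth the right-hand group is $H^3_{\rm syn}(\scrX,2)$, and on classes coming from $\scrX$ the map $\reg$ is the exponential of the syntomic regulator \cite[\S9]{Bes}.
\end{prg}

\begin{prg}[De Rham local systems]\label{prg:hodge}
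Let $\bN$ be a $p$-adic local system on a smooth $K$-curve $S$ whose stalks at closed points are de Rham. We use the following facts.
\begin{enumerate}[(a)]
\item There is an exact tensor functor $\bN\mapsto D(\bN)$ to algebraic filtered vector bundles with connection. The fiber of $D(\bN)$ at $t$ is $D_\dR(\bN_t)$, and $H^0_\dR(S,D(\bN))$ has the same dimension as $H^0(S_\Kb,\bN)$ (\cite{LZ}, \cite[Theorem 1.1]{DLLZ}). For a smooth proper family one obtains the Gauss--Manin connection \cite{Sch}.
\item Near $t_0\in S(K)$ the system $\bN$ is horizontal semistable after a finite extension of $K$ \cite{Shi}. So for $t$ near $t_0$ the $(\varphi,N,G_K)$-modules $D_{\rm pst}(\bN_t)$ are functorially identified, and this identification induces parallel transport on $D(\bN)$ (see also \cite[\S3]{BS}).
\end{enumerate}
\end{prg}

\begin{prp}\label{prp:reg}
The $\Q_p$-span in $H^1(K,T)$ of the regulators of the cycles with boundary zero contains $\exp(D_\dR(T)/F^0)$.
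\end{prp}
\begin{proof}
The cycles $(C,c)$ with $c\in K^*$ have regulator zero in $H^1(K,T)$. Let $\Delta$ be the span of their boundaries. It is enough to prove the statement for the cycles with boundary in $\Delta$. By duality, consider $\Q_p$-valued linear forms $\Lambda$ on $H^1(K,T)$ and $\beta$ on $(CH_1(\scrX_k)\ox\Q)/\Delta$ such that
\begin{equation}\label{eq:annih}
\Lambda(\reg\xi)+\beta(\partial\xi)=0\quad\text{for every cycle }\xi .
\end{equation}
Write $\Lambda\circ\exp=\Tr_{K/\Q_p}\langle\lambda,-\rangle$ with $\lambda\in F^1D_\dR(T^\vee)$. We have to show that $\lambda=0$.

\emph{Step 1: the cycles.} Apply Prop.~\ref{prp:sections} with $L=K$ and $r=2d+1$, and replace $S$ by $S'$. We will shrink $S$ and move $t_0$ slightly when needed. Apply Lemma~\ref{lmm:const} to the divisors $[u]+[u']-[u+u']-[0]$ near $(t_0,0,0)$. It gives a torsion free open subgroup of $E_t(K)$, of fixed radius for $t$ near $t_0$, such that $\partial(E_t,f)\in\Delta$ whenever $\dv f$ is supported in it. Replacing the $\sigma_k$ by multiples, we may assume that they take values in this subgroup.

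If $a\in\Z^r$ and $\ell_a(t)=0$, there is a function $f$ on $E_t$ with divisor $\sum a_k([\sigma_k(t)]-[0])$. Then
\[
\xi(a,t)=(E_t,f)-\sum a_k\eta_k(t)
\]
is a cycle. Near $t_0$ the number $\beta(\partial\xi(a,t))$ is a linear function of $a$ which does not depend on $t$.

\emph{Step 2: a local system.} Homology means $p$-adic homology over $\Kb$. Let $\bM_t$ be the first homology of $E_t$ relative to $\{0,\sigma_1(t),\dots,\sigma_r(t)\}$. It is the Kummer extension of $\Q_p^r$ by $H_1(E_t)$. Let $Z_t\subset X$ be the union of the images of $E_t$ and of the curves in the $\eta_k(t)$. Through the Kummer classes of its functions, each $\eta_k(t)$ has a Galois invariant relative homology class with boundary $\dv\eta_k(t)$. For $\gamma\in\bM_t$ above $a\in\Q_p^r$ put
\[
j(\gamma)=\phi_*\gamma-\sum a_k[\eta_k(t)]\in H_1(Z_t).
\]
We have $H_2(X)=V$ and $H_1(X)=0$. So the group $H_2(X,Z_t)=H^2(X_\Kb\setminus Z_t,\Q_p(2))$ pushes out to an extension of $H_1(Z_t)$ by $T$. Pulling back by $j$ and shrinking $S$, we get an exact sequence of de Rham local systems
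\[
0\to T\to\bL\to\bM\to0 .
\]
By \cite[\S9]{Jan}, $\reg\xi(a,t)$ is, up to a fixed sign, the image of the Kummer class of $f$ under the connecting map $H^0(K,\bM_t)\to H^1(K,T)$.

Let $\bL_1\subset\bL$ be the inverse image of $H_1(E_t)$. We claim that
\begin{equation}\label{eq:nosec}
H^0(S_\Kb,\bM)=0,\qquad H^0(S_\Kb,\bL_1^\vee)=0 .
\end{equation}
The system $H_1(E_t)$ has no invariants, as $\cE$ is not isotrivial. The first equality follows because the $\sigma_k$ are independent in the finitely generated group $\cE(S_\Kb)$. For the second, the connecting map $T^\vee\to H^1(S_\Kb,H^1(E_t))\subset H^2(\cE_\Kb)$ is $\pm\phi^*$. It is injective, since $\phi$ is generically finite and no non-zero class in $T^\vee$ is supported on a divisor.

\emph{Step 3: variation of the regulator.} Write $\nabla$ for the derivative along $d/dt$. Let $\tilde\omega\in F^1D(\bM^\vee)$ be the lift of $\omega$, and let $e_k$ be the horizontal sections dual to the basis of $\Q_p^r$. After shrinking $S$, the sections $\tilde\omega,\nabla\tilde\omega,e_1,\dots,e_r$ form a basis of $D(\bM^\vee)$. Lift $\lambda$ to an algebraic section $\tilde\lambda$ of $F^1D(\bL^\vee)$. Subtracting a multiple of $\tilde\omega$, we may assume that
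\[
\nabla\tilde\lambda=A\tilde\omega+\sum\psi_ke_k,\qquad \nabla^2\tilde\omega=P_1\nabla\tilde\omega+P_0\tilde\omega+\sum\mu_ke_k ,
\]
with coefficients in $\O(S)$. If $A=0$, the image of $\tilde\lambda$ in $D(\bL_1^\vee)$ is horizontal, so $\lambda=0$ by \eqref{eq:nosec} and \ref{prg:hodge}~(a). It remains to prove that $A=0$.

The Kummer class of a point of $E_t$ is the exponential of its logarithm \cite[3.10.1]{BK}, and $D_{\rm cris}(H_1(E_t))^{\varphi=1}=0$. So $a\in\Q_p^r$ has a unique lift $\gamma_a\in D_{\rm cris}(\bM_t)^{\varphi=1}$. After fixing the sign of $\tilde\omega$ we have $\langle\tilde\omega,\gamma_a\rangle=\ell_a$. By \ref{prg:hodge}~(b), $\gamma_a$ is horizontal near $t_0$. Choose horizontal lifts $\tilde\gamma_a$ to $D(\bL)$, linear in $a$.

The inverse image of the line through $\gamma_a$ in $D_{\rm pst}(\bL_t)$ is an extension of the unit object by $D_{\rm pst}(T)$, independent of $t$. Filter it by putting $\tilde\gamma_a$ in $F^0$. The result is weakly admissible, so it defines a class $\kappa(a)\in H^1(K,T)$, linear in $a$ and independent of $t$.

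When $\xi(a,t)$ is defined, $\gamma_a$ is the Kummer class of $f$. The regulator is then the same extension with its true filtration, which is given by a lift $\gamma^F\in F^0D_\dR(\bL_t)$ of $\gamma_a$. Up to fixed signs,
\[
\reg\xi(a,t)=\kappa(a)+\exp(\tilde\gamma_a-\gamma^F),\qquad\text{and}\qquad\langle\tilde\lambda,\gamma^F\rangle=0 .
\]
Let $\rho_a(t)$ be $\langle\tilde\lambda,\tilde\gamma_a\rangle$ plus a constant in $K$, linear in $a$, chosen to absorb $\Lambda(\kappa(a))$ and $\beta(\partial\xi(a,t))$. Then \eqref{eq:annih} becomes
\begin{equation}\label{eq:trace}
\ell_a(t)=0\quad\Longrightarrow\quad\Tr_{K/\Q_p}\rho_a(t)=0
\end{equation}
for $a\in\Q^r$ and $t$ near $t_0$. Regarding $\rho,\ell,\psi,\mu$ as linear forms in $a$, we also have
\begin{equation}\label{eq:ode}
\rho'=A\ell+\psi,\qquad\ell''=P_1\ell'+P_0\ell+\mu .
\end{equation}

\emph{Step 4: removing the trace.} By approximation \eqref{eq:trace} holds for $a\in\Q_p^r$ whenever the zero is simple. By Prop.~\ref{prp:sections}~(ii) such $a$ span the kernel of $\ell(t)$, so \eqref{eq:trace} holds for all $a\in\Q_p^r$. Thus the form $\sum_\iota\iota\rho(t)$ lies in the span of the $d$ independent forms $\iota\ell(t)$, where $\iota$ runs over the embeddings of $K$ in $\Kb$.

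This is expressed by the vanishing of minors. By \eqref{eq:separate} it remains true for independent variables $t_\iota$. Put $t_\iota=\iota t_0$ for $\iota\ne\mathrm{id}$. Let $W\subset\Kb^r$ be the common kernel of the forms $\iota\rho(t_0)$ and $\iota\ell(t_0)$ for these $\iota$. Then $\dim W\ge3$, and on $W$ we have $\rho=c\,\ell$ for a power series $c$ at $t_0$. By \eqref{eq:ode},
\begin{equation}\label{eq:last}
\psi=(c'-A)\,\ell+c\,\ell'\quad\text{on }W.
\end{equation}

\emph{Step 5: conclusion.} We use the Kummer theory behind Manin's theorem of the kernel. Let $\mathcal S$ be the solution space of the Picard--Fuchs equation $y''=P_1y'+P_0y$. Let $G\subset GL(\mathcal S)\ltimes\Hom(W,\mathcal S)$ be the differential Galois group over $\Kb(S)$ of the equations
\[
y''=P_1y'+P_0y+\mu_a,\qquad a\in W.
\]
Its linear part contains $SL(\mathcal S)$. So its translations form a subgroup $\Hom(W/W_0,\mathcal S)$ for some subspace $W_0$. For $a\in W_0$ the group $G$ acts on the solutions through its reductive linear part, hence with a fixed point. This rational solution gives a horizontal section of $D(\bM)$ above $a$, so $a=0$ by \eqref{eq:nosec}. Therefore $G$ contains all the translations.

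By \eqref{eq:last} we have $\psi\wedge\ell\wedge\ell'=0$ on $W$. Let $y_1,y_2$ be a basis of $\mathcal S$ and $\alpha_1,\alpha_2\in W^\vee$. Translate $\ell$ by $N(y_1\alpha_1+y_2\alpha_2)$ and take the coefficient of $N^2$. This gives $\psi\wedge\alpha_1\wedge\alpha_2=0$. As $\dim W\ge3$, we get $\psi=0$ on $W$. Finally $\ell\wedge\ell'\ne0$ on $W$ by Prop.~\ref{prp:sections}~(i). So \eqref{eq:last} gives $c=0$, and then $A=0$.
\end{proof}

\section{Divisible cycles}\label{sec:div}
For a prime $l$ we write $K(-;\Q_l)$ for $l$-completed $K$-theory with $l$ inverted, and $V_l$ for the rational Tate module of an abelian group. There is a natural surjection $K_1(-;\Q_l)\to V_lK_0(-)$ which kills the image of $K_1(-)$. Thomason's theorem \cite{Tho} and the Adams operations identify the map to $K(1)$-local $K$-theory with a map
\[
\ch:K_1(X;\Q_l)\longrightarrow\bigoplus_{i=1}^3H^{2i-1}(X,\Q_l(i)).
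\]

\begin{lmm}\label{lmm:count}
Under the assumptions of \ref{prg:setting}, the image of $K_1(\scrX;\Q_l)$ under $\ch$ is spanned by that of $K_1(\scrX)$.
\end{lmm}
\begin{proof}
For $l\ne p$ the map factors through the groups $H^{2i-1}(\scrX,\Q_l(i))=H^{2i-1}(\scrX_k,\Q_l(i))$, which vanish by weights. For $l=p$ we compare dimensions.

The span of $\ch K_1(\scrX)$ has dimension at least $23d$. Indeed $R^*$ contributes $d$ in weight one, and $R^*\cdot H^2$ contributes $d$ in weight three. A cycle with boundary zero gives an element of $K_1(X)\ox\Q$ whose boundary in $G_0(\scrX_k)\ox\Q$ is a combination of points. After a correction of weight three it comes from $\scrX$. By Prop.~\ref{prp:reg} these cycles, which include $\Pic X\ox R^*$, contribute at least $21d$ in weight two.

For the upper bound, take a finite affine cover of $\scrX$, and let $A_I$ be the henselizations along $p$ of the rings of the intersections. By proper base change and its affine analogue, the $p$-adic \'etale cohomology of $X$ is the homotopy limit of that of the $A_I[1/p]$. By \cite{Tho} the same holds for $K(1)$-local $K$-theory. Hence on $K_1(\scrX;\Q_p)$ the map $\ch$ factors through $\Pi=\pi_1\lim_IK(A_I;\Q_p)$.

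For a commutative ring $A$ henselian along $p$, the fiber of $K(A;\Q_p)\to K(A/p;\Q_p)$ is $\Sigma HC(A;\Q_p)$ \cite[Theorem A, Cor.~B]{AMMN}. As $\scrX$ is proper, we get an exact sequence
\[
HC_0(X/K)\to\Pi\to K_1(\scrX/p;\Q_p).
\]
The first term has $K$-dimension at most $\dim HH_0(X/K)+\dim HH_{-2}(X/K)=22+1$.

The last term is zero. Indeed, on $\mathbb F_p$-schemes $K(-;\Q_p)$ is nil-invariant and satisfies excision for closed covers \cite[Theorems A and C]{GH}. So it suffices to treat $K_1$ of the smooth surfaces $E_i$, $K_2$ of the double curves and $K_3$ of the triple points. By \cite{GL} the last two vanish, and the first is built from subgroups of $H^1(E_i,\Q_p(1))$ and $H^3(E_i,\Q_p(2))$. These vanish by the Weil conjectures for crystalline cohomology \cite[\S2]{CTSS}.
\end{proof}

\begin{prp}\label{prp:torsion}
The group $A_0(X)_\tors$ is finite.
\end{prp}
\begin{proof}
The $N$-torsion of $A_0(X)$ is finite for each $N$ \cite{CTSS}. By a norm argument we may therefore enlarge $K$ and assume \ref{prg:setting}. We have $A_0(X)_\tors=K_0(X)_\tors$. We first show that $V_lK_0(X)=0$.

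The kernel $\Sigma$ of the surjection $K_0(\scrX)\to K_0(X)$ is the image of $G_0(\scrX_k)$. It is finitely generated, by the N\'eron--Severi theorem and \cite{KS}. Let $\epsilon:K_0(\scrX)\to\Z^m$ record the Euler characteristics on the $E_i$ and on their hyperplane sections. By Riemann--Roch, $\Sigma\ox\Q$ is the group of vertical classes in $CH^*(\scrX)\ox\Q$. The map $\epsilon$ detects vertical divisors by Zariski's lemma, and vertical curves by Prop.~\ref{prp:vertical}. Closed points are torsion, since they lie on horizontal curves. So $\epsilon$ has finite kernel on $\Sigma$. It follows that $K_0(\scrX)_\tors\to K_0(X)_\tors$ has finite kernel and cokernel.

Thus every element of $V_lK_0(X)$ comes from $K_1(\scrX;\Q_l)$. By Lemma~\ref{lmm:count} it comes from the kernel of $\ch$. Now $V_lK_0(X)$ has weight two, and $\ch$ is injective in weight two, because motivic $H^3(X,\Z/l^n(2))$ injects into \'etale cohomology \cite{MS}. Hence $V_lK_0(X)=0$, and each primary component of $A_0(X)$ is finite.

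By \cite[Theorem 0.3]{SS} the group $A_0(X)$ is $l$-divisible for almost all $l$. For these $l$ the primary component is finite and divisible, hence zero.
\end{proof}

\begin{thr}[Closure of rational equivalence]\label{thr:closure}
Let $X$ be a K3 surface over a finite extension $K$ of $\Q_p$. Let $E$ be an \'etale $K$-algebra of degree $n$ and $z$ an effective zero-cycle of degree $n$. For $y\in X(E)$ the following conditions are equivalent:
\begin{enumerate}[(i)]
\item $[y]-[z]$ is divisible in $CH_0(X)$;
\item $y$ is a limit of points $y'\in X(E)$ with $[y']=[z]$ in $CH_0(X)$.
\end{enumerate}
The set of these $y$ is open and closed. As $z$ varies, at most $|A_0(X)_\tors|$ distinct non-empty sets arise.
\end{thr}
\begin{proof}
Let $N$ be the order of $A_0(X)_\tors$ and put $D=N\,A_0(X)$. Multiplication by $N$ identifies $A_0(X)/A_0(X)_\tors$ with $D$. By Cor.~\ref{crl:density}, $D$ is uniquely divisible, and so
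\[
A_0(X)=A_0(X)_\tors\oplus D .
\]
In particular a class of degree zero is divisible if and only if it vanishes modulo $N$. Since $X(E)\to CH_0(X)/N$ is locally constant, condition (i) defines an open and closed set, and (ii) implies (i). These sets are the fibers of a map to a coset of $A_0(X)/N$, which has $N$ elements.

Conversely assume (i). By Theorem~\ref{thr:density} there are points $y'$ arbitrarily near $y$ such that $[y']-[z]$ is torsion. If $y'$ is near enough to $y$, this class also lies in $D$. Hence it is zero.
\end{proof}

\end{document}
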